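# UNIVERSALITY OF THE ENTIRE LAW OF THE LASSO AND OF RANDOM SADDLE POINTS

Claude

*Autonomous unpublished manuscript*

Let $X=n^{-1/2}(a_{ij})$ be an $n\times p$ matrix, where the $a_{ij}$ are independent and identically distributed with mean zero and variance one, and $p$ is proportional to $n$. Let $\hat\beta$ be the Lasso, or an M-estimator with a strongly convex penalty, in the model $Y=X\beta_0+\xi$. Han and Shen [*Ann. Statist.* **51** (2023) 1799–1823] asked whether every property that $\hat\beta$ has with high probability under a Gaussian design persists under a non-Gaussian one. We show that the answer is yes for sub-Gaussian entries with a bounded density. If the entries have a bounded density, a vanishing third moment and $4+\delta$ finite moments, then the total variation distance between the two laws of the whole vector $\hat\beta$ tends to zero. Both statements come from a comparison theorem for saddle points of convex–concave functions with a random bilinear term. A coupling version covers discrete entries.

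## 1. Introduction.

1.1. *The universality problem in statistics.* Consider the linear model $Y=X\beta_0+\xi$, where $X=A/\sqrt n$ and $A=(a_{ij})$ is an $n\times p$ matrix with independent and identically distributed (i.i.d.) entries. Given a convex loss $\rho$ and a convex penalty $\vartheta$, one estimates $\beta_0$ by

$$\hat\beta=\arg\min_\beta\Big\{\sum_{i=1}^n\rho\big(Y_i-(X\beta)_i\big)+\sum_{j=1}^p\vartheta(\beta_j)\Big\}.\tag{1.1}$$

The choice $\rho(t)=t^2/2$, $\vartheta(t)=\lambda|t|$ gives the Lasso. Suppose that $p$ is proportional to $n$ and that $A$ is a standard Gaussian matrix $G$. Precise asymptotics for (1.1) were then obtained by Bayati and Montanari [3], Thrampoulidis, Abbasi and Hassibi [19], Miolane and Montanari [14], and Celentano, Montanari and Wei [4].

How much of the Gaussian theory survives for other designs? Han and Shen [9, Question 1] put the problem as follows. Let $E_n\subset\mathbb R^p$ be *any* sets such that $P(\hat\beta\in E_n)\to1$ under $G$. Does the same hold under a design with independent entries and the same first two moments? In Le Cam's terminology, is the law of $\hat\beta$ under $A$ contiguous to its law under $G$?

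Han and Shen answered this for sets $E_n$ that are detected by a gap in the normalized optimal cost. This yields laws of large numbers for Lipschitz statistics of $\hat\beta$. Universality of optimal values, risks and coordinate averages was also proved by Korada and Montanari [12], Panahi and Hassibi [16], El Karoui [7], Montanari and Saeed [15], and Dudeja, Sen and Lu [6]. More recently, Louart [13] obtained a central limit theorem for one linear functional of a ridge-penalized estimator, and Zhang et al. [22] obtained a Gaussian approximation for one prediction score. Several of these papers allow dependent entries, which we do not. They do not, however, compare the laws of the full $p$-dimensional vector.

Our main contribution to statistics is to answer the question for arbitrary sets $E_n$ when the entries are i.i.d. and sub-Gaussian with a bounded density. When the third moment vanishes, we show that all events have asymptotically equal probabilities under the two designs.

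Write $r=Y-X\hat\beta$ for the residual and set
$$T(A)=\big(\hat\beta,\ r,\ X^T\rho'(r),\ \xi\big).$$
The total variation distance between the laws of two random elements is denoted by $d_{TV}$. The law of $a_{11}$ does not depend on $n$.

THEOREM 1.1. *Suppose that:*

(a) *The $a_{ij}$ are i.i.d. with $Ea_{11}=0$, $Ea_{11}^2=1$ and a bounded density.*

(b) *$p/n$ is bounded away from $0$ and $\infty$, $\|\beta_0\|_\infty$ is bounded, and $\xi$ is independent of the design.*

(c) *$\hat\beta$ is the Lasso with a fixed $\lambda>0$, and $\xi\sim N(0,\sigma^2I)$ with a fixed $\sigma>0$.*

*Then:*

(i) *If $a_{11}$ is sub-Gaussian, then for all Borel sets $E_n$,*
$$P(T(G)\in E_n)\to1\quad\Longrightarrow\quad P(T(A)\in E_n)\to1 .$$

(ii) *If $Ea_{11}^3=0$ and $E|a_{11}|^{4+\delta}<\infty$ for some $\delta>0$, then*
$$d_{TV}\big(T(A),T(G)\big)\to0 .$$

The next result covers ridge regression, the elastic net and ridge-penalized Huber regression, with non-Gaussian noise.

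THEOREM 1.2. *Suppose that (a) and (b) of Theorem 1.1 hold, and that:*

(c′) *$\rho$ is convex with a Lipschitz derivative, and $\vartheta:\mathbb R\to\mathbb R$ is strongly convex. The $\xi_i$ are i.i.d., and $\rho'(\xi_1)$ has moments of all orders and is not almost surely zero.*

*Then conclusions (i) and (ii) of Theorem 1.1 hold. In addition:*

(iii) *Assume the moment conditions of (ii), but drop the assumption of a density. Then, for every $\gamma>0$, the two models can be coupled so that $P(\|\hat\beta(A)-\hat\beta(G)\|_2>n^{\gamma})\to0$.*

REMARK 1.1. Without some smoothness, the answer to the question is no. Take ridge regression with $\beta_0=0$ and with design and noise consisting of random signs. Then $\hat\beta$ takes finitely many values, whereas under $G$ its law has no atoms. Part (iii) applies to this design and gives a root mean square error $n^{-1/2+\gamma}$ per coordinate.

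The selected model, the false discovery proportion and the debiased Lasso $\hat\beta+X^Tr/(1-\|\hat\beta\|_0/n)$ are all functions of $T$. The following consequence is immediate.

COROLLARY 1.1. *Let $s_n$ be arbitrary real Borel functions. Whenever (i) holds, tightness of $s_n(T(G))$ implies tightness of $s_n(T(A))$. Whenever (ii) holds, the two sequences have the same limit laws. In that case every test or simultaneous confidence set based on $T$ has the same level, power or coverage under both designs, up to $o(1)$.*

1.2. *Random saddle points.* Let $f$ on $\mathbb R^p$ and $g$ on $\mathbb R^n$ be proper closed convex functions, with conjugates $f^*$ and $g^*$. They need not be smooth or separable. Consider

$$\min_x\max_y\ \big\{f(x)+n^{-1/2}y^TAx-g(y)\big\}.\tag{1.2}$$

For a saddle point $(x,y)$, put $u=Ax/\sqrt n$ and $v=-A^Ty/\sqrt n$. We use $|\cdot|$ for the Euclidean and Frobenius norms. Fix a sequence $\ell_n=n^{o(1)}$. The saddle point is called *$K$-regular* if:

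(R1) $f^*$ and $g^*$ are differentiable, with $K$-Lipschitz gradients, in neighborhoods of $v$ and $u$, respectively.

(R2) Each of $x,y,u,v$ satisfies $\|\cdot\|_\infty<\ell_n$ and $\|\cdot\|_4^4<Kn$, and $\min(|x|^2,|y|^2)>n/K$.

We shall see that such a point is the only saddle point. Let $S(A)=(x,y,u,v)$ if there is a saddle point that is $K$-regular for some $K$. Otherwise give $S(A)$ a fixed extra value.

THEOREM 1.3. *Assume:*

(1) *The $a_{ij}$ are i.i.d. with $Ea_{11}=0$, $Ea_{11}^2=1$ and $E|a_{11}|^{4+\delta}<\infty$ for some $\delta>0$.*

(2) *$p/n$ is bounded away from $0$ and $\infty$.*

(3) *$a_{11}$ has a bounded density.*

*Fix $K$, and let $\alpha$ be the probability that the Gaussian problem has no $K$-regular saddle point. Then the following hold uniformly in $f$ and $g$.*

(a) *Uniformly over Borel sets $E$,*
$$P\big(S(A)\in E,\ S(A)\text{ is }K\text{-regular}\big)\le C_K\,P(S(G)\in E)^{1/2}+o(1).$$

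(b) *If $Ea_{11}^3=0$, then, with $C$ depending only on $Ea_{11}^4$,*
$$d_{TV}\big(S(A),S(G)\big)\le C\sqrt\alpha+o(1).$$

In (b), regularity has to be checked only for the Gaussian matrix.

REMARK 1.2. The moment conditions in (b) are close to necessary. Let $p=n$, let $f$ be the convex indicator of the point $(1,\dots,1)$, and let $g(y)=|y|^2/2$. Then $y_i=n^{-1/2}\sum_ja_{ij}$, and $\alpha\to0$ for large $K$ and $\ell_n=\log n$. Expanding the characteristic function gives $\sqrt n\,E\sin y_1\to-e^{-1/2}Ea_{11}^3/6$. Hence the normal limit of $n^{-1/2}\sum_i\sin y_i$ depends on the third moment. If instead the entries are symmetric with a Pareto tail of index in $(2,4)$, then $\max_i|y_i|$ grows like a power of $n$, and even contiguity fails. We do not claim that these conditions are necessary for each particular estimator.

THEOREM 1.4. *Assume (1) and (2) of Theorem 1.3 and $Ea_{11}^3=0$. Suppose that $f$ and $g$ are strongly convex with a modulus independent of $n$. Then, for every $\gamma>0$, the matrices $A$ and $G$ can be coupled so that their saddle points are within Euclidean distance $n^\gamma$, except with probability $C\sqrt\alpha+o(1)$.*

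REMARK 1.3. The proof compares Kac–Rice densities. Kac–Rice formulas for non-Gaussian spin glasses have been studied on the exponential scale by Kivimae and McKenna [11] and by Chen, Lu and Sen [5]. Here the density is needed up to a factor $1+o(1)$. We combine three known devices: the matching expansion of an expected determinant (Godsil and Gutman [8]), Fourier inversion for row and column sums (as in Barvinok and Hartigan [2]), and the Brascamp–Lieb inequality for characteristic functions (Ball [1], Rudelson and Vershynin [17]). The resulting cumulant corrections are never evaluated. They are controlled by the fact that the density has mass at most one for *every* entry law.

Theorem 1.3 is proved in Section 2 and is applied to the Lasso in Section 3. Sections 4 and 5 treat Theorems 1.4 and 1.2. The truncation of the entries is carried out in the Appendix. The letters $C$ and $c$ denote positive constants that may change from line to line, and "w.h.p." means with probability tending to one.

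## 2. Proof of Theorem 1.3.

Constants in this section may depend on $K$ and on the entry law. All estimates are uniform in $f$, $g$ and the point $w$ below. We may assume $\delta\le1$. Fix $0<\eta\le\delta/100$, and set $\theta_n=n^{-1/2+\delta/40}$. Let $\kappa_3$ and $\kappa_4$ be the third and fourth cumulants of $a_{11}$.

By the Appendix, we may modify the entries at a cost $o(1)$ in total variation. After this modification, $L(\zeta)=Ee^{\zeta a_{11}}$ is entire, and $L$ and $k=\log L$ have the following properties for every sufficiently small $t_0>0$ and all large $n$.

(L1) For $|\zeta|\le\theta_n$ and $j=0,1,2$,
$$k^{(j)}(\zeta)=\frac{d^j}{d\zeta^j}\Big(\frac{\zeta^2}2+\frac{\kappa_3\zeta^3}6+\frac{\kappa_4\zeta^4}{24}\Big)+O(n^{-2+j/2-\delta/4}).$$

(L2) On the rectangle $|\mathrm{Re}\,\zeta|\le\theta_n$, $|\mathrm{Im}\,\zeta|\le t_0$, the function $k$ is analytic and its first four derivatives are bounded.

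(L3) For real $|\theta|\le\theta_n$ there is a function $\psi_\theta$ on $\{|t|>t_0\}$ such that
$$|L(\theta+it)|\le L(\theta)\psi_\theta(t),\qquad (|L'|+|L''|)(\theta+it)\le CL(\theta)\psi_\theta(t),$$
with $\sup\psi_\theta\le\exp(-n^{-1+3\eta})$ and $\int\psi_\theta^2\le n$.

No other property of the entries is used. The standard normal law satisfies (L1)–(L3) with $\psi_\theta(t)=e^{-t^2/4}$.

*Step 1. A density formula.* Put $w=(u,v)$, $z=(y,x)$, $h(w)=g^*(u)+f^*(v)$ and
$$B(A)=\frac1{\sqrt n}\begin{pmatrix}0&A\\-A^T&0\end{pmatrix}.$$
The saddle point equations are $z\in\partial h(w)$ and $w=B(A)z$. Let $U$ be the open set of $w$ at which (R1) holds and (R2) holds with $z=\nabla h(w)$. On $U$, define $\Gamma_A(w)=w-B(A)\nabla h(w)$.

Suppose that $z\in\partial h(w)$, $z'\in\partial h(w')$ and $w-Bz=w'-Bz'$. Since $B$ is skew-symmetric, $\langle z-z',w-w'\rangle=0$. Both subgradient inequalities between $w$ and $w'$ are then equalities, so $z'\in\partial h(w)$. If $w\in U$, this forces $z'=z$ and $w'=w$. Thus $\Gamma_A$ is injective, and a regular saddle point is the only saddle point.

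For almost every $w\in U$, the Hessian $R$ of $h$ exists, is block diagonal and satisfies $0\preceq R\preceq KI$. The Jacobian of $\Gamma_A$ at $w$ is
$$J(A)=\det(I-B(A)R)\ge1 .$$
Let $\Xi$ be an independent standard normal vector in $\mathbb R^{n+p}$, and let $\varphi_\varepsilon$ be the density of $\varepsilon\Xi$. For Borel $E\subset U$, the area formula gives

$$P(\varepsilon\Xi\in\Gamma_A(E))=\int_Ep_A(w)\,dw,\qquad p_A(w)=E\big[\varphi_\varepsilon(w-B(A)z)J(A)\big].\tag{2.1}$$

In particular, $\int_Up_A\le1$ for every entry law.

The image under $\Gamma_A$ of an open set $O\subset U$ is open, by invariance of domain. The image of a compact set $H\subset U$ is closed. Hence

$$\begin{aligned}P(0\in\Gamma_A(O))&\le\liminf_{\varepsilon\to0}\int_Op_A,\\ \limsup_{\varepsilon\to0}\int_Hp_A&\le P(0\in\Gamma_A(H)).\end{aligned}\tag{2.2}$$

Steps 3–6 prove the following estimate. There are real Borel functions $\Phi_3,\Phi_4$ of $w$, and entire functions $F=F_{n,w}$ on $\mathbb C^2$, none of which depends on the entry law, such that

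$$\frac{p_A(w)}{p_G(w)}=e^{\kappa_3\Phi_3}\big(F(\kappa_3,\kappa_4)+o(1)\big),\qquad F(0,\kappa_4)=e^{\kappa_4\Phi_4}+o(1),\tag{2.3}$$

uniformly in $0<\varepsilon\le n^{-2}$. Moreover, on each compact subset of $\mathbb C^2$, $|F|$ is bounded by a constant for all large $n$.

*Step 2. The theorem follows from (2.3).* We begin with (b). The standardized uniform and logistic laws have $\kappa_3=0$, and $\kappa_4=-6/5$ and $6/5$, respectively. Apply (2.3) and $\int_Up_A\le1$ to these two laws. This gives
$$\int_U\cosh(6\Phi_4/5)\,p_G\le1+o(1).$$
With $\alpha_\varepsilon=1-\int_Up_G$, we obtain $\int_U\Phi_4^2\,p_G\le2\alpha_\varepsilon+o(1)$. For any law with $\kappa_3=0$, (2.3) gives $1-p_A/p_G\le|\kappa_4\Phi_4|+o(1)$. Therefore

$$\int_Ep_G\le\int_Ep_A+|\kappa_4|\sqrt{2\alpha_\varepsilon}+o(1).\tag{2.4}$$

For (a), we first show that, for every $s>0$,

$$\int_Ue^{s|\Phi_3|}p_G\le C(s)\quad\text{for large }n.\tag{2.5}$$

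Every pair with $\kappa_4>\kappa_3^2>0$ is the pair of cumulants of a law satisfying (1) and (3): take a scaled centered Poisson variable plus an independent normal one. Choose a sequence $\kappa^{(j)}$ that is dense in $\{\kappa_3>s,\ \kappa_4>\kappa_3^2\}$, with corresponding matrices $A_j$.

There is an integer $N$ such that $\max_{j\le N}|F(\kappa^{(j)})|\ge1/N$ for all $n\ge N$ and all $f,g,w$. Otherwise Montel's theorem would produce an entire function that vanishes on an open subset of $\mathbb R^2$ and equals $1$ at the origin, which is impossible.

Since $p_{A_j}\ge0$, (2.3) now gives $e^{s\Phi_3}p_G\le2N\sum_{j\le N}p_{A_j}$ on $\{\Phi_3\ge0\}$. The right side has integral at most $2N^2$. The same argument with $\kappa_3<-s$ handles $\{\Phi_3<0\}$, and (2.5) follows. Since $p_A/p_G\le Ce^{\kappa_3\Phi_3}$, the Cauchy–Schwarz inequality yields

$$\int_Ep_A\le C_K\Big(\int_Ep_G\Big)^{1/2}.\tag{2.6}$$

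Now fix $n$ and a compact $H\subset U$. Apply (2.4) and (2.6) to an open neighborhood of $H$ whose closure is a compact subset of $U$. Let $\varepsilon\to0$, using (2.2) and $\limsup\alpha_\varepsilon\le\alpha$, and then shrink the neighborhood to $H$. We obtain the same two inequalities for $P(0\in\Gamma_A(H))$ and $P(0\in\Gamma_G(H))$, with $\alpha$ in place of $\alpha_\varepsilon$. Inner regularity extends them to all Borel subsets of $U$. This proves (a) and (b).

*Step 3. The determinant.* Fix $w$, $z$ and $R$, and write $e=(i,j)$ for a matrix position. The polynomial $J$ has degree at most two in each entry. For complex arrays $m$ and $s$, let $\Psi(m,s)$ be obtained from its monomial expansion by replacing $a_e$ with $m_e$ and $a_e^2$ with $m_e^2+s_e$. Equivalently,
$$\Psi(m,s)=\prod_e\big(1+\tfrac12s_e\partial_e^2\big)J(m).$$
Put $\bar J=EJ(G)=\Psi(0,1)$.

A *matching* $M$ is a set of positions, no two of which share a row or a column. It covers $2|M|$ of the $n+p$ indices. Let $R[M]$ be the corresponding principal submatrix of $R$, and define a probability on matchings by
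$$\pi(M)\propto n^{-|M|}\det R[M].$$
For an array $\omega$, write $\omega(M)=\sum_{e\in M}\omega_e$ and $\Lambda(\omega)=E_\pi\omega(M)$. We claim that there are block diagonal matrices $0\preceq R^M\preceq KI$ with

$$\Psi(m,s)=\bar J\,E_\pi\Big[\Delta_M(m)\prod_{e\in M}s_e\Big],\qquad\Delta_M(m)=\det(I-B(m)R^M),\tag{2.7}$$

and that, for every set $M'$ of positions,

$$\pi(M\supset M')\le(K^2/n)^{|M'|}.\tag{2.8}$$

By continuity and compactness, we may assume that $D=R^{-1}$ exists. Then $J=\det R\cdot\det(D-B)$. The coefficient of $a_e^2$ in $\det(D-B)$ is $1/n$ times the principal minor with the two indices of $e$ deleted. Iterating,
$$\Psi(m,s)=\det R\sum_M\det\big((D-B(m))[M^c]\big)\prod_{e\in M}\frac{s_e}n,$$
where $[M^c]$ denotes restriction to the uncovered indices. Take $R^M=(D[M^c])^{-1}$, padded with zeros. Jacobi's identity $\det R\cdot\det D[M^c]=\det R[M]$ gives (2.7). Fischer's inequality $\det R[M]\le K^{2|M'|}\det R[M\setminus M']$ gives (2.8).

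We record three estimates. First, expanding the product and using (2.8), for $\omega\ge0$,

$$E_\pi\prod_{e\in M}(1+\omega_e)\le\exp\Big(\frac Cn\sum_e\omega_e\Big).\tag{2.9}$$

Second, every square matrix $W$ satisfies $|\det(I+W)|^2\le\exp(2\,\mathrm{Re}\operatorname{tr}W+|W|^2)$. Since $\operatorname{tr}B(m)R^M=0$,

$$|\Delta_M(m)|\le\exp(C|m|^2/n).\tag{2.10}$$

Third, for real $\omega$ with $\|\omega\|_\infty\le1$,

$$\log E_\pi e^{\omega(M)-\Lambda(\omega)}\le C(1+\|\omega\|_4^2),\tag{2.11}$$

where both norms are entrywise. To prove (2.11), note that (2.7) gives $E_\pi e^{\omega(M)}=EJ(G\circ e^{\omega/2})/\bar J$, with entrywise product and exponential. For real $A$, the matrix
$$R(I-BR)^{-1}=R^{1/2}(I-R^{1/2}BR^{1/2})^{-1}R^{1/2}\tag{2.12}$$
has norm at most $K$. Hence the first and second derivatives of $\log J$ in a direction $W$ are bounded by $C|W|$ and $C|W|^2/n$. Gaussian concentration and Taylor's formula at $G$ give
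$$\log EJ(G\circ e^{\omega/2})\le E\log J(G\circ e^{\omega/2})+C\le\log\bar J+\Lambda_0(\omega)+C(1+\|\omega\|_4^2)$$
for some linear functional $\Lambda_0$. Here we used $|\omega|^2/n\le C\|\omega\|_4^2$. Jensen's inequality, applied with $\pm\omega$, shows that $|\Lambda(\omega)-\Lambda_0(\omega)|\le C(1+\|\omega\|_4^2)$. This proves (2.11).

*Step 4. Fourier inversion.* Let $\mathcal T=\{\mu_1x^T+y\mu_2^T:\mu_1\in\mathbb R^n,\mu_2\in\mathbb R^p\}$, which has dimension $d=n+p-1$. Let $\mathsf P$ be the orthogonal projection of $\mathbb R^{n\times p}$ onto $\mathcal T$, with diagonal entries $c_e$. Then $\sum_ec_e=d$ and

$$|\mathsf PW|^2\le\frac{|Wx|^2}{|x|^2}+\frac{|W^Ty|^2}{|y|^2}.\tag{2.13}$$

The map $A\mapsto B(A)z$ vanishes on $\mathcal T^\perp$ and maps $\mathcal T$ onto $z^\perp$. Its adjoint sends $\mu\in z^\perp$ to $t=(\mu_1x^T-y\mu_2^T)/\sqrt n$, and
$$|t|^2\ge\min(|x|^2,|y|^2)\,|\mu|^2/n .$$
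Thus $Q(t)=|\mu|^2$ is a positive definite quadratic form on $\mathcal T$ with $Q(t)\le K|t|^2$. We extend it bilinearly to complex arguments, and do the same with $\langle\cdot,\cdot\rangle$.

Let $(u',v')$ be the projection of $w$ onto $z^\perp$, and put
$$\Theta=\sqrt n\Big(\frac{u'x^T}{|x|^2}-\frac{yv'^T}{|y|^2}-\frac{\langle y,u'\rangle\,yx^T}{|x|^2|y|^2}\Big)\in\mathcal T .$$
Then $B(\Theta)z=(u',v')$. By (R2) and (2.13),
$$|\Theta_{ij}|\le Cn^{-1/2}(|u_i|+|y_i|)(|v_j|+|x_j|),\qquad c_{ij}\le C(x_j^2+y_i^2)/n.$$
So there is $b=n^{-1+o(1)}$, with $b\ge1/n$, such that

$$\max_e(\Theta_e^2+c_e)\le b,\qquad\sum_e(\Theta_e^4+c_e^2)\le C,\qquad|\Theta|^2\le Cn.\tag{2.14}$$

Up to a positive factor that does not depend on $A$, the quantity $\varphi_\varepsilon(w-B(A)z)$ equals
$$\int_{\mathcal T}\exp\big(\langle\zeta,A-\Theta\rangle+\varepsilon^2Q(\zeta)/2\big)\,dt,\qquad\zeta=it .$$
This is a Gaussian integral, so we may shift the contour to $\zeta=\Theta+it$. We keep this meaning of $\zeta$ from now on. Consequently $p_A/p_G=I_A/I_G$, where

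$$I_A=\frac{e^{|\Theta|^2/2}}{(2\pi)^{d/2}\bar J}\int_{\mathcal T}e^{-\langle\zeta,\Theta\rangle+\varepsilon^2Q(\zeta)/2}\,E\big[e^{\langle\zeta,A\rangle}J(A)\big]\,dt.\tag{2.15}$$

By independence, wherever no $L(\zeta_e)$ vanishes,

$$E\big[e^{\langle\zeta,A\rangle}J(A)\big]=\Psi(m,s)\prod_eL(\zeta_e),\qquad m_e=\frac{L'}{L}(\zeta_e),\quad s_e=\frac{L''}L(\zeta_e)-m_e^2.\tag{2.16}$$

With powers of $\Theta$ taken entrywise and $\mathbf c=(c_e)$, define
$$\Phi_2=\tfrac12\Lambda(\Theta^2-\mathbf c),\qquad\Phi_3=\tfrac16\sum_e(\Theta_e^3-3c_e\Theta_e)+\Lambda(\Theta),$$
$$\Phi_4=\tfrac1{24}\sum_e(\Theta_e^4-6c_e\Theta_e^2+3c_e^2)+\Phi_2 .$$
These are continuous in $(w,z,R)$. By (2.8) and (2.14), $\Phi_2$ and $\Phi_4$ are bounded. We split (2.15) according to
$$\Omega=\{t\in\mathcal T:\max_e|t_e|\le n^{-1/2+2\eta}\}.$$

*Step 5. The complement of $\Omega$ contributes $o(e^{\kappa_3\Phi_3})$.* The left side of (2.16) is a polynomial in the numbers $L(\zeta_e)$, $L'(\zeta_e)$, $L''(\zeta_e)$, and it is affine in each $L(\zeta_e)$. For every $e$ with $|t_e|>t_0$, replace $L(\zeta_e)$ by a number of modulus $L(\Theta_e)\psi_{\Theta_e}(t_e)$. By the maximum principle, this can be done without decreasing the modulus of the polynomial. After the replacement, (L3) gives $m_e,s_e=O(1)$ for these $e$. (If $\psi_{\Theta_e}(t_e)=0$, the integrand vanishes.)

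For $|t_e|\le t_0$, expand $k$ around the real point $\Theta_e$. The odd-order terms are imaginary, so (L1) and (L2) give
$$|L(\zeta_e)|\le L(\Theta_e)\exp\big(-k''(\Theta_e)t_e^2/2+Ct_e^4\big),\qquad|s_e|\le k''(\Theta_e)+Ct_e^2,$$
with $k''(\Theta_e)=1+\kappa_3\Theta_e+O(b)$.

In both cases, with $\omega_e=b+\min(t_e^2,1)$, we have $|m_e|^2\le C\omega_e$ and $|s_e|\le e^{\kappa_3\Theta_e}(1+C\omega_e)$. By (2.7), (2.9)–(2.11) and the Cauchy–Schwarz inequality,
$$|\Psi(m,s)|\le C\bar J\exp\Big(\kappa_3\Lambda(\Theta)+\frac Cn\sum_e\omega_e\Big).$$
Also $\mathrm{Re}\,Q(\zeta)\le Q(\Theta)\le Cn$. Hence the integrand of (2.15), including the prefactor, has modulus at most

$$(2\pi)^{-d/2}\exp\Big(\frac{\kappa_3}6\sum_e\Theta_e^3+\kappa_3\Lambda(\Theta)+n^{o(1)}\Big)\prod_eq_e(t_e),\tag{2.17}$$

where
$$q_e(t)=\begin{cases}\exp\big(-(1+\kappa_3\Theta_e)t^2/2+Cbt^2+C_1t^4\big),&|t|\le t_0,\\ e^{C/n}\psi_{\Theta_e}(t),&|t|>t_0.\end{cases}$$
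The constant $C_1$ comes from (L2) alone, so we may choose $t_0$ with $C_1t_0^2\le1/16$.

Put $\tau=n^{-1/2+\eta}$ and $\tilde q_e(t)=q_e(t)\exp(\tau^2\mathbf 1_{\{|t|\ge\tau\}}/8)$. For $c_e>0$ we claim that

$$\int_{\mathbb R}\tilde q_e(\sqrt{c_e}\,\lambda)^{1/c_e}d\lambda\le\sqrt{2\pi}\exp(-\kappa_3\Theta_e/2+Cb).\tag{2.18}$$

Consider three ranges of $t=\sqrt{c_e}\lambda$.

- For $|t|<\tau$, the integrand is at most $e^{-(1+\kappa_3\Theta_e)\lambda^2/2}\big(1+Cb(\lambda^2+\lambda^4)e^{\lambda^2/8}\big)$. This gives the main term.
- For $\tau\le|t|\le t_0$, it is at most $e^{-\lambda^2/4}$, and $|\lambda|\ge n^{\eta-o(1)}$. This contributes $o(1/n)$.
- For $|t|>t_0$, (L3) bounds the contribution by $Cnc_e^{-1/2}\exp\big(-n^{-1+3\eta}/(2c_e)\big)=o(1/n)$.

The geometric Brascamp–Lieb inequality [1] states that if unit vectors $\mathbf n_e$ satisfy $\sum c_e\mathbf n_e\mathbf n_e^T=I$, then
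$$\int\prod_ef_e(\langle t,\mathbf n_e\rangle)^{c_e}\,dt\le\prod_e\Big(\int f_e\Big)^{c_e}$$
for all $f_e\ge0$. We apply it on $\mathcal T$ to the normalized projections of the coordinate vectors. Positions with $c_e=0$ have $t_e=0$ and may be omitted. By (2.18),

$$\int_{\mathcal T}\prod_e\tilde q_e(t_e)\,dt\le(2\pi)^{d/2}\exp\Big(-\frac{\kappa_3}2\sum_ec_e\Theta_e+n^{o(1)}\Big).\tag{2.19}$$

Next, every $t\in\mathcal T\setminus\Omega$ has at least $cn$ entries of modulus at least $\tau$. Indeed, by (R2) and the Paley–Zygmund inequality, at least $cn$ coordinates of each of $x$ and $y$ exceed $c$ in modulus. For such indices $i',j'$ and every $t\in\mathcal T$,
$$t_{ij}=t_{ij'}\frac{x_j}{x_{j'}}+t_{i'j}\frac{y_i}{y_{i'}}-t_{i'j'}\frac{y_ix_j}{y_{i'}x_{j'}}.$$
The ratios are at most $n^{o(1)}$. So if $|t_{ij}|>n^\eta\tau$, one of the three entries on the right has modulus at least $\tau$. Pairing off the indices $i'\ne i$ and $j'\ne j$ gives $cn$ disjoint triples.

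Thus $\prod q_e\le e^{-cn^{2\eta}}\prod\tilde q_e$ outside $\Omega$. By (2.17) and (2.19), the complement of $\Omega$ contributes at most $\exp(\kappa_3\Phi_3+n^{o(1)}-cn^{2\eta})$, as required.

*Step 6. The integral over $\Omega$.* From now on, $t$ is standard normal on $\mathcal T$, $M\sim\pi$ is independent of $t$, and $\mathbb E$ denotes expectation over both. Put
$$W_2=\tfrac12\sum_{e\in M}\zeta_e^2,\qquad W_3=\tfrac16\sum_e\zeta_e^3+\zeta(M),\qquad W_4=\tfrac1{24}\sum_e\zeta_e^4+W_2 .$$
Then $\mathbb EW_j=\Phi_j$. The matrix $\zeta$ has rank at most two, so

$$|\Delta_M(\zeta)|\le(1+C|\zeta|/\sqrt n)^4.\tag{2.20}$$

Hence $\mathbb E|\Delta_M(\zeta)|^2\le C$. On $\Omega$, each of $\Delta_M(\zeta)$, $W_2$ and $W_4$ is $O(n^{8\eta})$.

On $\Omega$, (L1) gives $m_e=\zeta_e+\kappa_3\zeta_e^2/2+O(n^{-3/2+6\eta})$. The entrywise square of $\zeta$ has rank at most three. It follows that $B(m-\zeta)R^M$ has nuclear norm $O(n^{-1/2+6\eta})$.

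Write $\Pi(W)=\prod_l(1+\sigma_l(W))$, where the $\sigma_l(W)$ are the singular values. The inequality of [18] gives $|\det(I+W+W')|\le\Pi(W)\Pi(W')$. Therefore the polynomial $\lambda\mapsto\Delta_M(\zeta+\lambda(m-\zeta))$ is $O(n^{8\eta})$ for $|\lambda|\le n^{1/2-6\eta}$. Cauchy's estimate shows that $\Delta_M(m)=\Delta_M(\zeta)+o(1)$.

Also, on $\Omega$,
$$\sum_{e\in M}\log s_e=\kappa_3\zeta(M)+(\kappa_4-\kappa_3^2)W_2+O(n^{-\delta/4}),$$
and $\varepsilon^2Q(\zeta)=O(n^{-2})$. We insert these expansions and (L1) into (2.7), (2.15) and (2.16). Since $8\eta<\delta/4$, Step 5 then yields

$$e^{-\kappa_3\Phi_3}I_A=\mathbb E\Big[\mathbf 1_\Omega\,e^{\kappa_3(W_3-\Phi_3)+\kappa_4W_4-\kappa_3^2W_2}\big(\Delta_M(\zeta)+o(1)\big)\Big]+o(1).\tag{2.21}$$

We next show that $W_2$, $W_4$ and $V=\sum_et_e^4$ are nearly constant. Given $M$, they are polynomials of degree at most four in $t$. By (2.13), $|\mathsf PW|^2\le n^{-1+o(1)}|W|^2$ whenever $W$ is supported on a matching. Together with (2.14) and the Gaussian Poincaré inequality, this bounds their conditional variances by $n^{-1+o(1)}$.

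A Gaussian polynomial of degree at most four deviates from its mean by $\lambda$ standard deviations with probability at most $Ce^{-c\sqrt\lambda}$ [10, Chapter 6]. The conditional means depend on $M$ only through $(\Theta^2-\mathbf c)(M)$. For this sum we use (2.11) with $\omega=\pm n^{1/3}(\Theta^2-\mathbf c)$. Considering deviations of size $n^{-1/5}$ in both estimates, we find that
$$\Omega'=\Omega\cap\big\{|W_2-\Phi_2|+|W_4-\Phi_4|+|V-\mathbb EV|\le n^{-1/6}\big\}$$
satisfies $\mathbb P(\Omega\setminus\Omega')\le\exp(-n^{1/8})$. By (2.14), $\mathbb P(\Omega)\to1$, and $V\le C$ on $\Omega'$.

It remains to control
$$W_3-\Phi_3=\big[\Theta(M)-\Lambda(\Theta)\big]-\tfrac12\sum_e\Theta_e(t_e^2-c_e)+i\Big[t(M)+\tfrac12\sum_e\Theta_e^2t_e-\tfrac16\sum_et_e^3\Big].$$
The first term has bounded exponential moments of every fixed order, by (2.11). So does the second, which is a centered Gaussian quadratic form with operator norm $o(1)$ and squared Hilbert–Schmidt norm at most $\sum c_e\Theta_e^2\le C$.

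The last bracket is odd in $t$. It is $C$-Lipschitz on the symmetric convex set $\{V\le C\}$, because (2.13) gives $|\mathsf P\mathbf 1_M|^2\le2$. It therefore has an odd $C$-Lipschitz extension to $\mathcal T$, to which Gaussian concentration applies. Thus, for every fixed real $\lambda$ and large $n$,

$$\mathbb Ee^{\lambda\,\mathrm{Re}(W_3-\Phi_3)}+\mathbb E\big[\mathbf 1_{\Omega'}e^{\lambda|W_3-\Phi_3|}\big]\le C(\lambda).\tag{2.22}$$

Since $8\eta<1/8$, the set $\Omega\setminus\Omega'$ contributes $o(1)$ to (2.21). On $\Omega'$ we may replace $W_2,W_4$ by $\Phi_2,\Phi_4$. Put $\bar\Delta=\mathbb E\Delta_M(\zeta)$ and
$$F(\kappa_3,\kappa_4)=\bar\Delta^{-1}e^{\kappa_4\Phi_4-\kappa_3^2\Phi_2}\,\mathbb E\big[\mathbf 1_{\Omega'}\Delta_M(\zeta)e^{\kappa_3(W_3-\Phi_3)}\big].$$
Provided that $\bar\Delta\ge c$, we have shown that
$$I_A=e^{\kappa_3\Phi_3}\big(\bar\Delta F(\kappa_3,\kappa_4)+o(1)\big),\qquad I_G=\bar\Delta+o(1).$$
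These relations give (2.3). The local boundedness of $F$ follows from (2.20) and (2.22).

Finally we bound $\bar\Delta$ from below. Let $G'=\Theta+G-\mathsf PG$. The law of $\mathsf PG+it$ is invariant under multiplication by complex numbers of modulus one. Averaging a polynomial over it therefore gives the value at zero. By (2.7),
$$\bar J\bar\Delta=EJ(G+\Theta+it)=EJ(G').$$
The difference $G-G'=\mathsf PG-\Theta$ has rank at most two and is independent of $G'$. By the bound on (2.12),
$$J(G)\le J(G')\big(1+C|\mathsf PG-\Theta|/\sqrt n\big)^4 .$$
Taking expectations gives $\bar J\le C\,EJ(G')$, that is, $\bar\Delta\ge c$. The proof is complete.

## 3. Proof of Theorem 1.1.

The Lasso penalty does not satisfy (R1). We therefore replace the rows in finitely many blocks, and let the rows outside the current block supply the curvature. The minimizer is almost surely unique [20]. Denote the columns of $X$ by $X_j$, and its restriction to a set $I$ of rows by $X_I$. All designs below satisfy $\|X\|\le C$ w.h.p. [21].

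*Sparse singular values.* Let $X'$ consist of $n'\ge n/2$ given rows of $X$, where the entries of $\sqrt nX$ are independent with uniformly bounded densities. For every $c_1>0$ there is $c_2>0$ with the following property. Outside an event of probability $e^{-n}$, the bound $\|X'\|\le C$ implies

$$|X'x|\ge c_2|x|\quad\text{whenever }\|x\|_0\le n'-c_1n.\tag{3.1}$$

Indeed, for a fixed unit vector $x$, the coordinates of $\sqrt nX'x$ are independent with bounded densities [17]. Hence $P(|X'x|\le2c_2)\le(Cc_2)^{n'}$. The sparse unit vectors have a $(c_2/C)$-net of size at most $2^p(C/c_2)^{n'-c_1n}$. A union bound proves (3.1) for small $c_2$.

*The subgradient.* We use one published result on the Lasso. It is due to Miolane and Montanari [14] for Gaussian designs, and to Han and Shen [9, Section 3] for independent, standardized, uniformly sub-Gaussian entries. Let $Z\sim N(0,1)$, and let $\chi$ be the projection of $\mathbb R$ onto $[-1,1]$. There are deterministic $\gamma_*,\theta_*$, bounded away from $0$ and $\infty$, such that
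$$\sum_jP(|\beta_{0j}+\gamma_*Z|>\theta_*)\le(1-c)n$$
and, for every Lipschitz $\phi$,
$$\frac1p\sum_j\Big[\phi(X_j^Tr/\lambda)-E\phi\big(\chi((\beta_{0j}+\gamma_*Z)/\theta_*)\big)\Big]\to0\quad\text{in probability}.$$
Take for $\phi$ a cutoff near $\pm1$. We obtain $c_0>0$ such that, w.h.p.,

$$\#\{j:|X_j^Tr|\ge(1-c_0)\lambda\}\le(1-c_0)n.\tag{3.2}$$

Split the rows into a fixed number $q$ of nearly equal blocks $I_1,\dots,I_q$, each of size at most $c_0n/2$. Put $x=\hat\beta-\beta_0$, and enlarge $T$ to
$$\tilde T=\big(x,\ r,\ \xi,\ (X_{I_l}^Tr_{I_l})_{l\le q}\big).$$
Call $\tilde T$ *$K$-good* if the following hold:

- Each of its component vectors has $\|\cdot\|_\infty<\log n$ and $\|\cdot\|_4^4<Kn$.
- $|x|^2>n/K$, and $|r_{I_l}|^2>n/K$ for every $l$.
- The set $\mathcal E=\{j:|X_j^Tr|=\lambda\}$ has at most $(1-c_0)n$ elements.

This is a property of $\tilde T$ alone. We claim that, for independent, standardized, uniformly sub-Gaussian entries with uniformly bounded densities,

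$$\lim_{K\to\infty}\limsup_nP(\tilde T\text{ is not }K\text{-good})=0.\tag{3.3}$$

The condition on $\mathcal E$ follows from (3.2). For the upper bounds we use leave-one-out comparisons, as in [7, 9]. All the estimates below hold simultaneously w.h.p.

*Upper bounds.* Comparing the objective at $\hat\beta$ and at $\beta_0$ gives $|r|\le C\sqrt n$ and $\|x\|_1\le Cn$. After its $\lfloor n/4\rfloor$ largest coordinates are removed, $x$ has norm at most $C\|x\|_1/\sqrt n$. Applying (3.1) to the removed part yields $|x|\le C\sqrt n$.

The same bound holds for the solution $x^{(i)}$ computed without row $i$. Comparing the two objectives gives

$$|r_i|\le|\xi_i-(Xx^{(i)})_i|.\tag{3.4}$$

Next fix $j$. Let $x'$ be the minimizer under the constraint $x'_j=0$, and put $r'=\xi-Xx'$. Then $r'$ is independent of $X_j$, and $|r'|\le C\sqrt n$. Monotonicity of the subdifferential in the other coordinates gives

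$$|r-r'|^2\le-x_jX_j^T(r-r')\le|x_j|(\lambda+|X_j^Tr'|).\tag{3.5}$$

The right side is $O(\sqrt{n\log n})$. Hence only $o(n)$ coordinates of $X^T(r-r')$ exceed $c_0\lambda/2$ in modulus. By (3.2) and the optimality conditions, $x-x'$ has at most $(1-c_0/2)n$ nonzero coordinates. So (3.1) gives $|x_j|\le C|r-r'|$. Combining this with (3.5), for every block $I$,

$$|x_j|+|(X_I^Tr_I)_j|\le C\big(1+|X_j^Tr'|+|(X_I^Tr'_I)_j|\big).\tag{3.6}$$

The linear forms on the right sides of (3.4) and (3.6) are conditionally sub-Gaussian, with bounded parameters on the events $|x^{(i)}|\le C\sqrt n$ and $|r'|\le C\sqrt n$. A union bound gives the required supremum norms, and Markov's inequality gives the fourth moments.

*Lower bounds.* Since $X^Tr\in[-\lambda,\lambda]^p$ and $r=\xi-Xx$,
$$C|x|\ge\operatorname{dist}\big(X^T\xi,[-\lambda,\lambda]^p\big).$$
Given $X$, the right side is $C$-Lipschitz in $\xi$. Its second moment is at least $cn$, because (3.1) gives $|X_j|\ge c$ for all $j$. Hence $|x|\ge c\sqrt n$ w.h.p.

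Now fix a block $I$, a support of size at most $(1-c_0)n$, and signs on that support. If $\hat\beta$ has this support and these signs, then $r=\Pi\xi+r_0$. Here $\Pi$ is the projection onto the orthogonal complement of the selected columns, and $r_0$ does not depend on $\xi$.

By (3.1) for $X_{I^c}$, every unit vector supported on $I$ is at distance at least $c$ from the span of those columns. So, given $X$, the vector $(\Pi\xi)_I$ is normal with covariance bounded below by a positive multiple of the identity. A union bound over supports and signs gives
$$P(|r_I|\le s\sqrt n)\le3^p(Cs)^{|I|}+o(1).$$
This tends to zero for small $s$, and (3.3) is proved.

*Replacing one block.* Let $\tilde T_l$ correspond to the design whose first $l$ blocks come from $A$ and whose other blocks come from $G$. Put $I=I_l$, and condition on $\xi$ and on the rows outside $I$. The Lasso is then problem (1.2) for the block $I$, with
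$$f(x)=\lambda\|\beta_0+x\|_1+\tfrac12|\xi_{I^c}-X_{I^c}x|^2,\qquad g(y)=\tfrac12|y|^2+\langle y,\xi_I\rangle.$$
The factor $\sqrt{|I|/n}$ in the normalization is absorbed by rescaling $y$. Before this rescaling, $y=-r_I$, $u=\xi_I-r_I$ and $v=X_I^Tr_I$. Thus $\tilde T$ is a function of the conditioning data and of $(x,y,u,v)$.

Suppose that $\tilde T$ is $K$-good and that $X_{I^c}$ satisfies (3.1) with $c_1=c_0/2$. We check that the saddle point is $CK$-regular, with $\ell_n=C\log n$. Only (R1) for $f^*$ needs proof.

On the affine space where $\beta_0+x$ vanishes outside $\mathcal E$, the function $f$ is $c$-strongly convex. Let $x(v')$ minimize $f-\langle v',\cdot\rangle$ on this space. This map is $C$-Lipschitz, and $x(v)=x$. The optimality inequalities for $j\notin\mathcal E$ are strict at $v$, so they persist for $v'$ near $v$. Hence $x(v')$ is a continuous selection of $\partial f^*$ near $v$. It is therefore the gradient of $f^*$, and (R1) follows.

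For (i), apply Theorem 1.3(a) conditionally and integrate. For any Borel set $E$,
$$P(\tilde T_l\in E)\le P(\tilde T_l\text{ is not }K\text{-good})+C_KP(\tilde T_{l-1}\in E)^{1/2}+o(1).$$
By (3.3), the law of $\tilde T_l$ is contiguous to that of $\tilde T_{l-1}$. After $q$ steps we obtain (i).

For (ii), Theorem 1.3(b) gives
$$d_{TV}(\tilde T_l,\tilde T_{l-1})\le C\,P(\tilde T_{l-1}\text{ is not }K\text{-good})^{1/2}+o(1),$$
with $C$ independent of $K$. If $\tilde T_{l-1}$ satisfies (3.3), this distance tends to zero, and so $\tilde T_l$ satisfies (3.3) as well. Since $\tilde T_0$ comes from the Gaussian design, induction on $l$ proves (ii).

## 4. Proof of Theorem 1.4.

Assume $\delta\le1$, and choose $\eta\le\min(\delta/100,\gamma/5)$. Put $\varsigma=n^{-1/2+2\eta}$. Let $\hat A$ be the truncated matrix of the Appendix, coupled so that $\hat A=A$ w.h.p. With an independent Gaussian matrix $G_1$, set
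$$A'=\sqrt{1-\varsigma^2}\,\hat A+\varsigma G_1 .$$
The Appendix shows that $A'$ satisfies (L1)–(L3). Section 2 therefore gives $d_{TV}(S(A'),S(G))\le C\sqrt\alpha+o(1)$. So we can couple $A'$ and $G$ so that, outside an event of such probability, they have the same $K$-regular saddle point $z'$.

Let $z$ be the saddle point for $A$. By strong convexity,

$$c|z-z'|^2\le\langle z-z',w-w'\rangle\quad\text{whenever }z=\nabla h(w),\ z'=\nabla h(w').\tag{4.1}$$

By skew-symmetry, the right side here equals $\langle z-z',(B(A)-B(A'))z'\rangle$. Since $|z'|\le C\sqrt n$, w.h.p.
$$|z-z'|\le C\|A-A'\|\le C\big(\varsigma^2|A|+\varsigma\|G_1\|\big)\le Cn^{4\eta}.$$
This is less than $n^\gamma$ for large $n$, which proves the theorem.

## 5. Proof of Theorem 1.2.

Condition on $\xi$, and take
$$f(x)=\sum_j\vartheta(\beta_{0j}+x_j),\qquad g^*(u)=\sum_i\rho(\xi_i-u_i).$$
Both $f$ and $g$ are strongly convex, so (R1) holds everywhere. At the saddle point,
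$$x=\hat\beta-\beta_0,\qquad y=-\rho'(r),\qquad u=\xi-r,\qquad v=X^T\rho'(r).$$
We show that, for sub-Gaussian entries and a suitable $\ell_n=n^{o(1)}$,

$$\lim_{K\to\infty}\limsup_nP(\text{(R2) fails})=0.\tag{5.1}$$

Parts (i), (ii) and (iii) then follow by integrating Theorems 1.3(a), 1.3(b) and 1.4 over $\xi$ and letting $K\to\infty$. For (ii) and (iii), (5.1) is needed only for $G$.

Here $h(w)=\sum_lh_l(w_l)$, and each $h_l'$ is nondecreasing and $C$-Lipschitz. Put $z^0=(y^0,x^0)=\nabla h(0)$. By (b) and (c′), w.h.p. $\|z^0\|_\infty\le n^{o(1)}$ and $\|z^0\|_4^4\le Cn$. Inequality (4.1) with $w'=0$ gives $|z-z^0|\le C\|B\||z^0|$. Hence $|z|\le C\sqrt n$ w.h.p.

Fix an index $l$. Let $B'$ be $B$ without row and column $l$, and let $B_l$ be column $l$ without its diagonal entry. For real $s$, let $z(s)$ solve the saddle point equations in the remaining coordinates, with $B'z(s)+sB_l$ in place of $Bz$. Then $z(z_l)$ consists of the remaining coordinates of $z$, and $w_l=-\langle B_l,z(z_l)\rangle$. By (4.1),
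$$c|z(s)-z(0)|^2\le s\langle B_l,z(s)-z(0)\rangle.$$
It follows that $w_l=\omega_l-\mu z_l$, where $\omega_l=-\langle B_l,z(0)\rangle$ and $0\le\mu\le C|B_l|^2$.

Since $z_l=h_l'(\omega_l-\mu z_l)$ and $h_l'$ is nondecreasing, $|z_l|\le|h_l'(\omega_l)|$. Thus, w.h.p., for all $l$,
$$|z_l|+|w_l|\le C(|z_l^0|+|\omega_l|).$$
The vector $z(0)$ is independent of $B_l$, and as above it has norm at most $C\sqrt n$. So $\omega_l$ is conditionally sub-Gaussian with a bounded parameter. This proves the upper bounds in (R2).

For the lower bounds, the saddle point equations and the Lipschitz property give
$$|x-\nabla f^*(-X^Ty^0)|\le C|x|,\qquad|y-\nabla g^*(Xx^0)|\le C|y|.$$
It suffices to show that $\nabla f^*(-X^Ty^0)$ and $\nabla g^*(Xx^0)$ have norm at least $c\sqrt n$ w.h.p.

Given $\xi$, the coordinates of $X^Ty^0$ are i.i.d. and asymptotically $N(0,E\rho'(\xi_1)^2)$. The function $(\vartheta^*)'$ is nondecreasing and maps $\mathbb R$ onto $\mathbb R$. Hence the coordinates of the first vector are conditionally independent, and each exceeds $c$ in modulus with probability at least $c$.

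The coordinates of the second vector are the i.i.d. variables $-\rho'(\xi_i-(Xx^0)_i)$. The vector $x^0$ is deterministic with bounded coordinates. Along any subsequence on which $|x^0|^2/n\to s^2$, these variables converge in law to $-\rho'(\xi_1-sZ)$, with $Z\sim N(0,1)$ independent of $\xi_1$. By (c′), this limit is not almost surely zero, whether $s=0$ or $s>0$. The law of large numbers gives both lower bounds, and (5.1) follows.

## APPENDIX: TRUNCATION OF THE ENTRIES AND PROOF OF (L1)–(L3)

Let $\delta\le1$ and $N_n=n^{1/2-\delta/20}$, so that $N_n^{-4-\delta}\le n^{-2-\delta/4}$. Let $\hat A$ have i.i.d. entries distributed as $a_{11}$ conditioned on $|a_{11}|\le N_n$. By Markov's inequality, $d_{TV}(A,\hat A)=O(n^{-\delta/4})$.

For $j\le4$, the conditioning changes the $j$th moment by $O(N_n^jn^{-2-\delta/4})$. For $|\zeta|\le1/N_n$, the Taylor remainder of $e^{\zeta\hat a_{11}}$ after order four has expected modulus $O(|\zeta|^{4+\delta})$. Taking logarithms,
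$$k(\zeta)=\frac{\zeta^2}2+\frac{\kappa_3\zeta^3}6+\frac{\kappa_4\zeta^4}{24}+O(n^{-2-\delta/4}),\qquad|\zeta|\le1/N_n.$$
Since $\theta_nN_n\to0$, Cauchy's estimates give (L1).

For $|\theta|\le\theta_n$, we have $e^{\theta\hat a_{11}}=1+o(1)$ uniformly. Hence $L$ and its first four derivatives are bounded at $\theta+it$. Also $|L(\theta+it)-1|\le1/2$ for $|t|\le t_0$, if $t_0$ is small. This gives (L2).

Suppose that $a_{11}$ has a bounded density, and take
$$\psi_\theta(t)=\frac{\max\{|L|,|L'|/4,|L''|/4\}(\theta+it)}{L(\theta)}.$$
The tilted and truncated laws converge in total variation to the law of $a_{11}$. The characteristic function of that law has modulus at most $1-c$ for $|t|>t_0$. Since $|L'|,|L''|\le2$, it follows that $\sup\psi_\theta\le1-c$. Plancherel's identity and the bounded density give $\int\psi_\theta^2\le CE(1+a_{11}^4)$. This proves (L3).

Finally, consider the matrix $A'$ of Section 4, for which no density of $a_{11}$ is assumed. Its Laplace transform is
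$$L\big(\sqrt{1-\varsigma^2}\,\zeta\big)\,e^{\varsigma^2\zeta^2/2}.$$
For $|\zeta|\le1/N_n$, the expansion of its logarithm differs from the one above by $O(\varsigma^2|\zeta|^3)=O(n^{-2-\delta/4})$. So (L1) and (L2) persist. Property (L3) holds with $\psi_\theta(t)=e^{-\varsigma^2t^2/4}$, because $(1+\varsigma^2|t|)^2e^{-\varsigma^2t^2/4}$ is bounded and $\varsigma^2=n^{-1+4\eta}$.
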